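\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\fB}{\mathfrak B}
\DeclareMathOperator{\Es}{Es}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Laplacian random walk on a torus in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Above its critical dimension a lattice model is expected to forget the lattice, and the usual way to guess its exponents is to solve it on a complete graph. Benjamini and Kozma \cite{BK} confirmed this guess for loop-erased random walk on a torus. They made the same guess for a one-parameter deformation of that model. We show that there it is wrong.

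Let $b$ and $e$ be two points of the torus $\Z^d/(N\Z)^d$ and let $\alpha>0$. The \textbf{$\alpha$-Laplacian random walk} starts at $X_0=b$. Given $\gamma_t=\{X_0,\dots,X_t\}$, let $f_t$ be $1$ at $e$, $0$ on $\gamma_t$, and harmonic elsewhere. The walk steps to a neighbor $y$ of $X_t$ with probability proportional to $f_t(y)^\alpha$, and stops at $e$. On $\Z^d$ the rule is the same, with $f_t(y)$ the probability that simple random walk from $y$ never hits $\gamma_t$. The model goes back to \cite{LEP}.

For $\alpha=1$ this is loop-erased random walk \cite{L87}, which is well understood in high dimensions. It converges to Brownian motion \cite{L80}. On a torus of dimension $d\ge5$ its length is of order $N^{d/2}$ \cite{BK} and has a limit law \cite{PR}. Of the three conjectures in \cite{BK}, the one on dimension $4$ was settled by Schweinsberg \cite{S} and the one on transitive graphs by Cai \cite{C}. The third concerns $\alpha\ne1$, where there are no loops to erase and no spanning tree. Lawler \cite{L06} gave a heuristic treatment of the planar case, and Kozma and Yadin \cite{KY} studied $\alpha=\infty$, but we know of no published result on the length for finite $\alpha\neq1$.

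On a complete graph with $V$ vertices the length is of order $V^{1/(1+\alpha)}$. Accordingly, the conjecture in \cite{BK} is that for $\alpha\le1$ and $d>2(1+\alpha)/\alpha$ the typical length on the torus is $N^{d/(1+\alpha)}$. We prove that near $\alpha=1$ the exponent does not depend on $\alpha$ at all. Let $L$ be the length of the walk and $L_\rho$ the first time it is within distance $\rho$ of $e$.

\begin{thm}\label{thm:torus}
There is a $d_0$ such that for each $d\ge d_0$ there are $\delta_0>0$ and $C$ with the following property. Let $|\alpha-1|<\delta_0$, $|b-e|\ge N/4$ and $\lambda\ge4$. Then
\begin{align*}
\limsup_{N\to\infty}\PP(L\le\lambda^{-1}N^{d/2})&\le C\lambda^{-2},\\
\lim_{\rho\to\infty}\limsup_{N\to\infty}\PP(L_\rho>\lambda N^{d/2})&\le C\lambda^{-2}.
\end{align*}
Further,
\[
\limsup_{\alpha\to1}\limsup_{N\to\infty}\PP(L>\lambda N^{d/2})\le C\lambda^{-2}.
\]
\end{thm}

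In particular, for every $\alpha$ in an interval around $1$ the length lies between two constant multiples of $N^{d/2}$ with probability at least $0.99$, once $N$ is large. For $\alpha<1$ this is smaller than $N^{d/(1+\alpha)}$ by a power of $N$, so \textbf{the conjecture is false}. The proof also gives the scaling limit of the nearest-neighbor walk on $\Z^d$.

\begin{thm}\label{thm:clt}
Let $d\ge d_0$, $|\alpha-1|<\delta_0$, and let $Y$ be the $\alpha$-Laplacian walk on $\Z^d$. Then $k^{-1/2}Y_{\lfloor kt\rfloor}$ converges in law to a non-zero multiple of standard Brownian motion.
\end{thm}

Here is a heuristic account of why the complete graph misleads. Away from the path, $f_t(x)$ is roughly proportional to $t^{-1}+|x-e|^{2-d}$. The complete graph sees only the effect of the second term on the last step. On the torus that term acts from a distance $t^{1/(d-2)}$. The walk resembles a diffusion with generator $\frac12\Delta+\kappa\nabla\log f_t\cdot\nabla$, where $\kappa=1$ for $\alpha=1$. As long as $\kappa>\frac12$, a walk which comes this close is pulled into $e$. A ball of that radius has capacity of order $t$, so the walk is stopped at rate $t/N^d$, whatever the value of $\alpha$. For $\kappa<\frac12$ the same reasoning gives the rate $t^{2\kappa}/N^d$. This suggests a replacement for the conjecture.

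\begin{conj}
For each $\alpha>0$ and large $d$ there is a $\kappa=\kappa(\alpha,d)$, tending to $\alpha$ as $d\to\infty$, such that $L=N^{d/(1+\min\{1,2\kappa\})+o(1)}$.
\end{conj}

Our results are perturbative and do not reach the predicted transition. The constant $d_0$ is enormous and $\delta_0$ depends on $d$. Also, for fixed $\alpha$ we cannot exclude a small probability that the walk comes within a bounded distance of $e$ and then fails to finish quickly. This is why theorem \ref{thm:torus} has two upper bounds.

\subsection{About the proof}

Where the path is sparse, the walk forgets its past quickly and behaves like the diffusion above. However, in $N^{d/2}$ steps the path forms dense lumps of unbounded size. Inside a lump we know nothing, and we must show that lumps neither grow without limit nor link up into long corridors.

A capacity estimate shows that a large lump has many exposed points, and each of them gave the walk a chance to leave for good. We show that such a chance succeeds with polynomial probability, with an exponent \emph{independent of $d$}. In high dimensions the number of chances wins. But the estimate of a single chance uses the diffusion approximation, which uses sparseness. The argument is therefore an induction on the scale, started by comparison with $\alpha=1$.

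Induction through times at which the walk is locally free of its past is due to Elboim and Sly \cite{ES}. The use of capacity to rule out dense regions is due to Elboim and Kozma \cite{EK}, for once-reinforced walk. Their interaction has range one, while ours has infinite range. To rule out corridors we embed a binary tree in a path, as in R\'ath's proof for random interlacements \cite{R}.

\subsection{Reading recommendations}

Sections \ref{sec:good}--\ref{sec:ind} form one induction, whose core is in sections \ref{sec:traps} and \ref{sec:escape}. A reader who accepts formula (\ref{eq:stop}), proposition \ref{prop:trap} and lemma \ref{lem:drift} may go directly to section \ref{sec:torus}. Facts about simple and loop-erased random walk are collected in the appendix.

\subsection{Standard notations}

The graph norm is $|x|$, the Euclidean norm is $\|x\|$, and $B(x,\rho)$ is a ball in the graph metric. The $L^2$ norm of a random vector is $\|\cdot\|_2$, and $\Delta$ is the continuous Laplacian. Simple random walk is $S$, with transition probabilities $p_i$, Green function $G$ and hitting times $\tau_A$. We put $U_A(z)=\sum_{y\in A}G(z,y)$ and $\Es_A(x)=\PP_x(S_i\notin A\ \forall i\ge1)$. We ignore rounding of large numbers.

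On $\Z^d$ the walk \textbf{with past} $(A,x)$, where $A\ni x$ is finite, starts at $x$ with $\gamma_0=A$. The \textbf{fresh} walk $Y$ has past $(\{0\},0)$.

Constants $C,c$ may depend on $d$, unless called absolute. Parameters are chosen in the order
\[
d,\quad r_0,\quad \varepsilon,\quad r_1,\quad \lambda_1,\quad j_*,\quad \delta_0,
\]
each large (for $\varepsilon,\delta_0$, small) in terms of the previous ones. No constant depends on $\alpha$ or $j_*$. We shall use that, from any past,
\begin{equation}\label{eq:close}
\text{the laws of $k$ steps for $\alpha$ and for $1$ differ by at most }Ck|\alpha-1|
\end{equation}
in total variation. This holds because $|x^\alpha-x|\le C|\alpha-1|$ on $[0,1]$.

\section{Good paths}\label{sec:good}

Put $\theta=10^6$ and $\mu=d^{0.9}$.

\begin{defn}
Given a finite set $A$, a vertex $z$ is \textbf{thick} if $|A\cap B(z,\rho)|>\mu\rho^\theta$ for some integer $\rho\ge1$. Otherwise it is \textbf{thin}.
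\end{defn}

By (\ref{eq:unif}) in the appendix, if $d$ is large and $z$ is thin then
\begin{equation}\label{eq:thin}
\sum_{y\in A\setminus\{z\}}\sum_{i\ge1}i\,p_i(y-z)\le\tfrac1{100}.
\end{equation}
This also bounds $\sum_{y\in A}|y-z|G(z,y)$, and bounds $U_A(z)$ if $z\notin A$.

A \textbf{scale function} for a walk is a $1$-Lipschitz function $r(x)\ge0$ such that $B(x,r(x))$ is a copy of a ball of $\Z^d$, does not contain $e$, and meets the initial past only in points of one fixed geodesic. For the fresh walk any constant will do. We use it only where $r\ge r_0$, and $o(1)$ refers to $r\to\infty$. To a scale $r$ we attach
\[
Q=r^{1/1000},\quad m=Q^{10^{-13}},\quad u=Q^{10^{-6}},\quad n=u^{100},\quad w=n^{10}=Q^{1/1000}.
\]
Thus $m^\theta=u^{1/10}$. We take $d$ so large that $u^{-d/20}\le r^{-100}$.

\begin{defn}
A set $\gamma$ is \textbf{good at $x$} if, with $r=r(x)$, the set $\gamma\cap B(x,Q)$ has at most $Q^4$ points, and its thick vertices contain no path from $x$ to distance $m$. The state at time $t$ is \textbf{good} if $\gamma_t$ is good throughout $B(X_t,r(X_t)/4)$.
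\end{defn}

Unless stated otherwise, $\tau$ is a stopping time before which the state is good. A set of $2Q^4$ points can violate thinness only at radii below $Q^{1/100}$. So in a good region thickness is a local notion, independent of which nearby center $x$ is used, and most vertices are thin and off the path. Goodness has three further consequences.
\begin{enumerate}
\item[(G1)] Let a function vanish on $\gamma$ and be harmonic elsewhere near $y$. If it is non-negative at the thin vertices within $3m$ of $y$, it is non-negative at $y$. This is the maximum principle on the thick component of $y$.
\item[(G2)] Among any $u^{1/5}$ consecutive times before $\tau$ there is one at which the tip is thin. Otherwise the tips form a thick path. Such a path stays within $Cm$ of a thin vertex, so it has at most $\mu(Cm)^\theta$ points.
\item[(G3)] If $\gamma$ is good in a region $\Omega$ of diameter $O(r)$, then $\sum_{y\in\gamma\cap\Omega}(Q+|y-z|)^{2-d}\le CQ^{4-d}r^2\le r^{-20}$ for all $z$.
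\end{enumerate}

\begin{lem}\label{lem:harnack}
Let $\fB_\rho,\fB_{2\rho},\fB_{4\rho}$ be concentric Euclidean balls on which the scale is of order $\rho$, and let $\gamma$ be good throughout $\fB_{4\rho}$. Let $f\ge0$ vanish on $\gamma$ and be harmonic on $\fB_{4\rho}\setminus\gamma$. Then $f(y)\le Cf(z)$ for all $y,z\in\fB_\rho$ with $z$ thin and not in $\gamma$.
\end{lem}

\begin{proof}
Let $G'$ be the Green function of $\fB_{4\rho}$ and $G''$ that of $\fB_{4\rho}\setminus\gamma$. By balayage, on $\fB_{2\rho}$ the function $f$ is a non-negative combination of the functions $G''(x,\cdot)$, with $x$ on the boundary of $\fB_{2\rho}$. So it suffices to show $G''(x,y)\le CG''(x,z)$. By (G1) we may assume that $x$ is thin, off $\gamma$, and within $3m$ of that boundary. Then $G''(x,y)\le C\rho^{2-d}$, while
\[
G''(x,z)\ge G'(x,z)-\sum_{x'\in\gamma}G'(x,x')G'(x',z).
\]
By (\ref{eq:thin}), the terms with $x'$ within $Q$ of $x$ or of $z$ add up to at most $(\frac1{50}+o(1))G'(x,z)$. The others are negligible by (G3). Since $G'(x,z)\ge c\rho^{2-d}$, we are done.
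\end{proof}

We say that a good state has \textbf{field} $a\in\mathbb R^d$ if $\|a\|\le C/r$ and, for some $h_0>0$,
\begin{equation}\label{eq:field}
|f_t(z)/h_0-1-a\cdot(z-X_t)|\le C(Q^2r^{-2}+U(z))\qquad\forall z\in B(X_t,Q),
\end{equation}
where $U=U_{\gamma_t\cap B(X_t,r/4)}$. Every good state has a field. Indeed, let $h$ be the harmonic extension of $f_t$ into the Euclidean ball of radius $r/20d$ around $X_t$. Then $0\le h-f_t\le U\sup f_t$, and $\sup f_t\le Ch(X_t)$ by lemma \ref{lem:harnack}. The difference estimates for $h$ give (\ref{eq:field}) with $a=\nabla\log h(X_t)$. We write $a_s$ for any adapted choice of field at time $s$.

Next we remove the far past. Fix a good state at time $t$ and a center $x$ within $Q^{1/2}$ of $X_t$. Put $A_s=\gamma_s\cap B(x,Q)$, and let $\PP^0$ be the law of the walk on $\Z^d$ with past $(A_t,X_t)$. Let $f^0_s$ be the probability that $S$ avoids $A_s$, and define $H_s$ and $\xi_s$ by
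\begin{gather*}
f^0_s(z)H_s(z)=z-\EE_z[S(\tau_{A_s});\,\tau_{A_s}<\infty],\\
\xi_s=H_s(X_{s+1})-\EE^0[H_s(X_{s+1})\mid\cF_s].
\end{gather*}
The $\xi_s$ are martingale differences under $\PP^0$. We set them to $0$ from time $\tau$ on.

\begin{lem}\label{lem:kernel}
Let $t\le s<\min\{t+Q^{1/10},\tau\}$. Then $\|H_s(X_{s+1})-X_s\|\le Cm$. The same steps are possible at time $s$ under $\PP$ and $\PP^0$, and the ratio of their probabilities is
\[
1+\alpha\,a_s\cdot\xi_s+O(Q^2r^{-2}).
\]
In particular, for the path stopped at $\min\{t+Q^{1/10},\tau\}$, the density $d\PP/d\PP^0$ lies in $[\frac12,2]$.
\end{lem}

\begin{proof}
Both $f^0_s$ and $f^0_sH_s$ vanish on $A_s$ and are harmonic elsewhere. At a thin $z\notin A_s$, (\ref{eq:thin}) gives $f_s^0(z)\ge0.99$ and $\|H_s(z)-z\|\le1$. So (G1) gives the first claim.

Let $\Phi=f^0_s\,(1+a_s\cdot(H_s-X_s))$. This is $1+a_s\cdot(z-X_s)+O(U_{A_s}(z))$. Hence on $B(X_s,Q/2)$ the function $f_s/h_0-\Phi$ vanishes on $A_s$, is harmonic elsewhere, and is $O(Q^2r^{-2}+U)$. Start $S$ from a point $z$ within $4m$ of $X_s$. The mean of $G(\cdot,y)$ at its exit point from that ball is at most $C(Q+|y-z|)^{2-d}$. So by (G3), $|f_s/h_0-\Phi|\le CQ^2r^{-2}$ at $z$. By (G1), $|f_s/h_0-\Phi|\le CQ^2r^{-2}f^0_s$ at the neighbors of $X_s$. Raise to the power $\alpha$ and normalize.
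\end{proof}

\section{Forgetting the past}\label{sec:forget}

The influence of a point $y\neq0$ on step $j$ of the fresh walk is measured by
\[
I_j(y)=\EE\,\PP_{Y_{j+1}}\big(S\text{ hits }y\ \big|\ S\text{ avoids }Y[0,j]\big).
\]
Put $p=0.495d$. Our induction hypothesis is
\begin{equation}\tag{H$_j$}
I_j(y)\le\bar I_j(y):=\begin{cases}2\sum_{i>j}p_i(y)&j<j_*\\ (j+\|y\|^2)^{-p}&j\ge j_*\end{cases}\qquad\forall y\ne0.
\end{equation}
For $\alpha=1$, $I_j(y)$ is the probability that the underlying simple random walk hits $y$ after its last visit to $Y_j$. So the first bound holds for all $j$, without the factor $2$. Once $\alpha$ is close to $1$, each of the finitely many paths of length $j_*$ is at most twice as likely as for $\alpha=1$. Hence (H$_j$) holds for $j<j_*$.

\emph{From now until section \ref{sec:ind}, when working at scale $r$ we assume \textup{(H$_j$)} for $j\le Q^{1/10}$.} Note that $\bar I_j(y)\le C(1+j+\|y\|^2)^{-p}$. Since $\PP(Y_{j+1}=y)\le I_j(y)$, (\ref{eq:unif}) gives
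\begin{equation}\label{eq:spread}
\PP(Y_j\in B(z,j^{1/4}))\le\min\{C'j^{-10\theta},\,Cj^{-d/5}\}\qquad\forall z,
\end{equation}
where $C'$ is absolute.

A walk $X$ with past $(A,x)$ can be coupled to a fresh walk started at $x$. Suppose that they agree up to step $j$, and let $\pi_j$ be the step distribution of $Y$. Then that of $X$ is proportional to $\pi_j(y)\chi_j(y)^\alpha$, where $\chi_j(y)\le1$ is the probability that $S$ from $y$ avoids $A$ given that it avoids $Y[0,j]$. In particular it dominates $\pi_j\chi_j^\alpha$. So let $X$ follow the step of $Y$ with probability $\chi_j(Y_{j+1})^\alpha$. Otherwise we \textbf{reject}, and $X$ steps according to the remaining mass. Then
\begin{equation}\label{eq:reject}
\PP(\text{first rejection at step }j)\le2\sum_{y\in A\setminus\{x\}}\bar I_j(y-x).
\end{equation}
Call $(A,x)$ \textbf{safe} if the sum of the right side over all $j$ is at most $\frac14$. If $x$ is thin and $j_*$ is large, then by (\ref{eq:thin}) this sum is at most $\frac1{10}$.

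We shall also keep track of $\omega_s=\sum_{y\in A_s}(1+|y-X_s|)^{-d/2}$.

\begin{lem}\label{lem:forget}
Start $\PP^0$ from a good state at time $t$. Let $t'\le t+4n$ and $\pi=\PP^0(\tau\le t')$.
\begin{enumerate}
\item Let $\mathsf R$ be a sign change of a coordinate or a transposition of two coordinates. The law of the increments of $X$ between times $t+u/4$ and $t'$ is within $\pi+r^{-20}$ of an $\mathsf R$-invariant law. If $t'\ge t+n/2$, then $|X_{t'}-X_t|\ge n^{1/5}$ with probability at least $1-\pi-o(1)$.
\item Suppose that a fresh walk $X'$ stays good at scale $r$ for $5n$ steps with probability at least $1-r^{-20}$. Then $X$ and $X'$ can be coupled so that, off an event of probability $\pi+r^{-15}$, the following holds. For some $|k|\le u$ and all $t+2u\le s<t'$, the step of $X$ at time $s$ equals the step of $X'$ at time $s-t+k$, and the corresponding values of $\xi$ and $\omega$ differ by at most $r^{-10}$.
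\end{enumerate}
\end{lem}

\begin{proof}
Wait until the tip is thin, and then start the coupling with a new fresh walk $Y$. After a rejection, begin again. For part (1), accept a step only with the smaller of the two probabilities belonging to $Y$ and to $\mathsf RY$. An attempt then lasts until $t'$ with probability at least $\frac45$, and the law of $Y$ on this event is $\mathsf R$-invariant.

By (G2) each wait takes at most $u^{1/5}$ steps, unless $\tau$ occurs. By (\ref{eq:reject}), an attempt is rejected after more than $u^{1/5}$ steps with probability at most $CQ^4u^{(1-p)/5}$. So, up to an error $\pi+r^{-20}$, the successful attempt is among the first $u^{1/5}$ and starts before $t+u/4$. This proves the first claim, and the second follows from (\ref{eq:spread}).

For part (2), wait until each of $X$ and $X'$ has a thin tip, and couple both to the same $Y$, again with the smaller acceptance probability. As before, a successful attempt starts within $u/4$ steps of both. By (\ref{eq:spread}), with probability $1-r^{-20}$ the walk $Y$ is at distance at least $u^{1/4}$ from both earlier pasts at all later steps $j\ge u$. These pasts then change $\omega$ by at most $r^{-19}$. They change $f^0$ and $f^0(H-X_s)$ by at most $r^{-19}$ near the tip, where $f^0\ge0.99$ at thin vertices off the path. By (G1), $H$ and the step distribution agree with those of $Y$ up to $r^{-12}$.
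\end{proof}

For a function $\varphi$ on $\mathbb R^d$, let $M_k$ be the supremum of $\|\nabla^k\varphi\|$ within distance $4n$ of the tip. In the next lemma $u$ and $n$ may be changed by factors between $\frac12$ and $2$.

\begin{lem}\label{lem:block}
Let $t<\tau$ and $\pi=\PP(\tau\le t+4n\mid\cF_t)$. There are $\cF_t$-measurable $D$ and $v$, with $\|D\|\le w/r$ and $1\le v\le w$, such that for every $\varphi\in C^3$
\[
\EE[\varphi(X_{t+u+n})-\varphi(X_{t+u})\mid\cF_t]=\cL\varphi+O(w\pi(M_1+M_2)),
\]
where
\[
\cL\varphi=D\cdot\nabla\varphi(X_t)+\tfrac v2\Delta\varphi(X_t)+O(w(M_3+M_2/r)).
\]
\end{lem}

\begin{proof}
If $\pi\ge n^{-5}$, the last error term covers everything, for any $D$ and $v$ of size $O(n)$. So let $\pi<n^{-5}$ and put $W=X_{t+u+n}-X_{t+u}$. By Taylor's formula the increment of $\varphi$ is
\[
\nabla\varphi(X_t)\cdot W+\nabla^2\varphi(X_t)\big[W,\tfrac12W+X_{t+u}-X_t\big]+O(n^3M_3).
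\]
By lemma \ref{lem:kernel}, off the event $\{\tau\le t+4n\}$ the density $d\PP/d\PP^0$ on this block is $1+\alpha\sum_sa_s\cdot\xi_s+O(nQ^2r^{-2})$. By lemma \ref{lem:forget}, $\EE^0W=O(n(\pi+r^{-20}))$. So the first order term has the required form, with
\begin{equation}\label{eq:D}
D=\alpha\,\EE^0\Big[W\sum_{s=t}^{t+u+n-1}a_s\cdot\xi_s\Big]+O(r^{-3/2}).
\end{equation}
In the second order term we may replace $\PP$ by $\PP^0$. Lemma \ref{lem:forget} at time $t+u/2$ shows that $W\otimes(X_{t+u/2}-X_t)$ has negligible mean. The same lemma at time $t$ shows that the mean of $W\otimes(W+2(X_{t+u}-X_{t+u/2}))$ is a scalar matrix $vI$. Both hold up to $O(n^2(\pi+r^{-20}))$. Finally $\|W\|_2\ge cn^{1/5}\gg u$, so $v=(1+o(1))\|W\|_2^2/d\in[1,w]$.
\end{proof}

To apply the lemma, cut time into blocks by $t_{k+1}=t_k+n(X_{t_k})$, and observe the walk at the times $t_k+u(X_{t_{k-1}})$. Let $\sigma\le\tau$ be a stopping time. Suppose that $\varphi>0$ and $w(M_1+M_2)=o(\varphi)$ up to $\sigma$. Summing over blocks gives
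\begin{equation}\label{eq:stop}
(1+o(1))\,\EE\varphi(X_\sigma)=(1+o(1))\,\varphi(X_0)+\EE\sum_{t_k<\sigma}\cL\varphi.
\end{equation}
Indeed, the terms containing $\pi$ come from the bounded number of blocks that begin less than $4n$ steps before $\tau$, so they add up to $o(1)\EE\varphi(X_\sigma)$. All our $\sigma$ are bounded, since the walk avoids itself and is stopped in a finite region. If $\varphi$ also depends on time, add $n\partial_t\varphi$ to $\cL\varphi$, and include $\partial_t\nabla\varphi$ and $\partial_t^2\varphi$ in $M_3$.

\section{Traps}\label{sec:traps}

This is the statement proved by the induction, along with (H$_j$).

\begin{prop}\label{prop:trap}
Take any of our walks with a scale function, and a vertex $x$ with $r=r(x)\ge r_0$. Let $\tau$ be a stopping time such that, for $t<\tau$, the set $\gamma_t$ is good throughout $B(x,r/2)$ and has at most $r^{0.7d}$ points there. Then
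\[
\PP(\tau<\infty,\ \gamma_\tau\text{ is not good at }x)\le\exp(-r^c).
\]
\end{prop}

We apply it with $\tau$ no later than the first time goodness fails anywhere, and sum over $x$. For example, the fresh walk stays good at scale $r$ for $r$ steps with probability at least $1-Cr^d\exp(-r^c)$.

The proof uses the next lemma for $\lambda\le Q$ only. That lemma is proved in section \ref{sec:escape}, from the proposition at scales below $\lambda$. Given $\lambda$ and $A$, put $R=\lambda^{\theta/d}$ and $\ell=R^{0.999}$, and let $\cD$ be the set of vertices within Euclidean distance $\ell$ of $A$.

\begin{lem}\label{lem:escape}
Let $\lambda>\lambda_1$ and $y\in A$, with $|A\cap B(y,\rho)|\le5^\theta\mu\max\{\rho,\lambda\}^\theta$ for all $\rho$. Suppose that some vertex $z$ has $y$ as a nearest point of $A$ in the Euclidean metric, that $\ell<\|z-y\|\le\ell+1$, and that $\PP_z(S\text{ avoids }\cD)\ge R^{-5}$. Then with probability at least $R^{-50}$ the walk with past $(A,y)$ reaches a safe state within $R^3$ steps.
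\end{lem}

\begin{proof}[Proof of proposition \ref{prop:trap}]
\emph{Step 1: leaving for good.} Let $Q^{1/100}\le\rho\le Q$. We claim that from any state with $|X_t-x|\ge\rho^{1.1}$,
\begin{equation}\label{eq:noreturn}
\PP(X\text{ visits }B(x,\rho)\text{ between }t\text{ and }\tau\mid\cF_t)\le\tfrac14.
\end{equation}
The function $\varphi=\|z-x\|^{3-d}$ has $\Delta\varphi=-(d-3)\|z-x\|^{-2}\varphi$. So $\cL\varphi\le0$ outside $B(x,\rho)$, up to distance $r^{0.9}$. By (\ref{eq:stop}), from distance $\rho'$ the walk hits $B(x,\rho)$ before reaching distance $r^{0.9}$ with probability at most $C(\rho/\rho')^{d-3}$. It can come back to distance $r^{0.9}/2$ at most $r^{0.7d}$ times, and each return leads to $B(x,\rho)$ with probability at most $r^{-0.85d}$. This proves (\ref{eq:noreturn}).

Now use (\ref{eq:stop}) with $\varphi=4Q^{2.2}-\|z-x\|^2$, for which $\cL\varphi\le-1$. It shows that the expected time to reach distance $Q^{1.1}$ is at most $Q^{2.3}$. So after any visit to $B(x,Q)$, with probability at least $\frac12$ there is no visit more than $Q^3$ steps later and before $\tau$. Therefore $A:=\gamma_\tau\cap B(x,Q)$ has more than $Q^4$ points with probability at most $2^{-Q/3}$. From now on we assume that $|A|\le Q^4$ and that there is an $A$-thick path from $x$ to distance $m$.

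\emph{Step 2: a sparse subset of the thick path.} To a path from $x$ that reaches distance $4^h$ we attach $2^h$ of its points, called leaves. For $h=0$ take $x$. For $h>0$ take the leaves of order $h-1$ of the path itself, and those of the path restarted at its first point at distance $3\cdot4^{h-1}$ from $x$. The leaves lie in $B(x,4^h-1)$, and the two halves are more than $4^{h-1}$ apart. So a ball of radius $\rho\geq1$ contains at most $C\sqrt\rho$ leaves.

Take $4^h\le m<4^{h+1}$ and $k=2^h$. Counting the displacements at the branch points, the logarithm of the number of possible sets of leaves is at most
\begin{equation}\label{eq:entropy}
C\sum_{i<h}2^{h-i}\min\{4^i\log d,\ d(i+1)\}\le Ck\sqrt d\log d.
\end{equation}
The constants in this step and the next are absolute.

For a leaf $y$, let $\rho(y)$ be the largest integer $\rho$ with $|A\cap B(y,\rho)|>\mu\rho^\theta$. For some $\rho$, at least $k/2\rho^2$ leaves have $\rho(y)=\rho$. Put $\lambda=\mu^{1/\theta}\rho$, so that $d^{0.9}\le\lambda^\theta\le Q^4$. Among these leaves we can select $ck\lambda^{-3}$ whose balls $B(y,\lambda^2)$ are disjoint.

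\emph{Step 3: the total chance of leaving is small.} Fix a set of leaves and a value of $\rho$. Let $\Sigma$ be the union of $B(y,\lambda^2)$ over all leaves, and let $J=\lambda^{10}$. Let $E_t$ be the event that there is no visit to $\Sigma$ in $[t+J,\tau)$, and put
\[
\Gamma=\sum_{t<\tau}1\{X_t\in\Sigma\}\,\PP(E_t\mid\cF_t).
\]
At most $J$ times $t<\tau$ satisfy both $X_t\in\Sigma$ and $E_t$. So from any stopping time on, the expected further increase of $\Gamma$ is at most $J$. By Markov's inequality and iteration, $\PP(\Gamma\ge g)\le2e^{-cg/J}$.

We show below that each selected leaf $y$ contributes at least $d^{0.8}\lambda^{100}$ to $\Gamma$ through the visits to $B(y,\lambda^2)$. Then $\Gamma\ge ckd^{0.8}\lambda^{97}$, which has probability at most $\exp(-kd^{0.7}\rho)$. Summing over $\rho$ and over the sets of leaves, using (\ref{eq:entropy}), gives at most $e^{-k}$. Since $k\ge\sqrt m/2$, the proposition follows.

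To bound the contributions, use $\PP^0$ with center $x$, and put $T=Q^{1/10}$. Let $E'_t$ be the event that $X$ avoids $\Sigma$ during $[t+J,t+T]$ and that $|X_{t+T}-x|\ge Q^{1/50}$. Since $\Sigma\subset B(x,Q^{1/100})$, lemma \ref{lem:kernel} and (\ref{eq:noreturn}) give $\PP(E_t\mid\cF_t)\ge\frac14\PP^0(E'_t)$. Suppose that a fresh walk is started anywhere, at a time before $t+J/2$. At its step $j$ it has at most $C\sqrt j$ leaves within reach. So by (\ref{eq:spread}) it violates the two conditions of $E'_t$ with probability at most $\lambda^{-5\theta}$.

Finally, put $A^*=A\cap B(y,\rho)$, so that $|A^*|\ge\lambda^\theta$. All points of $A\cap B(y,\lambda^2)$ were visited before $\tau$, except for $X_\tau$ and at most $2\lambda^2+1$ points of the initial geodesic.

\emph{Step 4: the contribution when $\lambda\le\lambda_1$.} For $\alpha=1$, the walk with past $(A_t,X_t)$ and the fresh walk both have laws dominating the law of the loop-erasure of $S$, restricted to the event that $S$ avoids $A_t$ after time $0$. By (\ref{eq:close}), for our $\alpha$ their first $j_*$ steps can be made to agree with probability at least $\Es_A(X_t)-Cj_*|\alpha-1|$. Continue with the coupling (\ref{eq:reject}). By the maximality of $\rho$, the chance of a later rejection is as small as we like if $j_*$ is large in terms of $\lambda_1$. Hence
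\[
\PP^0(E'_t)\ge\Es_A(X_t)-\lambda^{-4\theta}.
\]
For $x'\in A^*$, the last exit decomposition reads $1=\sum_{z\in A}G(x',z)\Es_A(z)$. By (\ref{eq:unif}) and the maximality of $\rho$, the points $z\notin B(y,\lambda^2)$ contribute at most $\frac12$. Sum over $x'\in A^*$ and use (\ref{eq:unif2}) to get
\[
\sum_{z\in A\cap B(y,\lambda^2)}\Es_A(z)\ge c\lambda^{0.99\theta},
\]
with $c$ absolute. The sum has at most $\lambda^{3\theta}$ terms. So the contribution of $y$ is at least $\lambda^{0.98\theta}\ge d^{0.8}\lambda^{100}$.

\emph{Step 5: the contribution when $\lambda>\lambda_1$.} Now write $1=\sum_{z\in\cD}G(x',z)\Es_{\cD}(z)$ for $x'\in A^*$. The points $z\notin B(y,2\lambda)$ contribute at most $C\ell^d\lambda^{\theta+2-d}=o(1)$. At most $CR^{2d}$ points of $\cD$ lie in $B(y,2\lambda)$. So by (\ref{eq:vol}), those with $\Es_{\cD}(z)<R^{-5}$ contribute at most $C/R$. Summing over $x'$ and using (\ref{eq:vol}) again, at least $cR^{d-2}$ points $z\in\cD\cap B(y,2\lambda)$ have $\Es_{\cD}(z)\ge R^{-5}$.

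Each of them has a neighbor outside $\cD$ from which $S$ avoids $\cD$ with probability at least $R^{-5}$. Assign to it a point of $A$ nearest to that neighbor. A point of $A$ is assigned at most $C\ell^d$ times, so we obtain at least $cR^{d-2}\ell^{-d}=c\lambda^{1000}R^{-2}$ points.

When the walk visited such a point, its past $A_t\subset A$ satisfied the assumptions of lemma \ref{lem:escape}. Since $R^3\le J/2$, at that time $\PP^0(E'_t)\ge\frac12R^{-50}$. The contribution of $y$ is thus at least $\lambda^{900}\ge d^{0.8}\lambda^{100}$.
\end{proof}

For $\alpha=1$ we may take $j_*=\lambda_1=\infty$, and step 5 is not needed. So \emph{for $\alpha=1$ the proposition is now proved at all scales.}

\section{The drift}\label{sec:drift}

We now show that the walk responds to a field almost as a Doob transform does.

\begin{lem}\label{lem:drift}
There is a constant $C_1$ with the following property. Given $\varepsilon>0$, let $r_1$ be large and $\alpha$ close to $1$. Let $r\ge r_1$, and assume proposition \ref{prop:trap} up to scale $r$. Then in lemma \ref{lem:block} we may take $cn\le v\le Cn$ and
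\begin{equation}\label{eq:drift}
\|D-va\|\le v(\varepsilon\|a\|+C\kappa)+r^{-1.4},
\end{equation}
whenever $a$ and $\kappa$ are $\cF_t$-measurable and $\|a_s-a\|\le\kappa$ during the block, up to $\tau$. If $\pi<n^{-5}$, the expected number of $s\in[t,t+n)$ with $\omega_s\le C_1$ is at least $n/20$.
\end{lem}

\begin{proof}
As before we may assume $\pi<n^{-5}$. For a window of $k$ consecutive times consider the three quantities
\begin{gather*}
k^{-1/2}\Big\|\sum(X_{s+1}-X_s)\Big\|_2,\qquad k^{-1/2}\Big\|\sum(X_{s+1}-X_s-\xi_s)\Big\|_2,\\
k^{-1}\EE\sum(1-\omega_s/C_1)_+.
\end{gather*}
Let $\beta_1(k),\beta_2(k),\beta_3(k)$ be their values for the first $k$ steps of the fresh walk, with $A_s=Y[0,s]$. For that walk $\|\xi_s\|\le C(s+1)$ always, by the maximum principle in a ball of radius $C(s+1)$.

Take a window of length between $n/2$ and $2n$, starting within $2u$ of $t$, and let $n^{0.6}\le k\le n^{0.7}$. We claim that its three quantities under $\PP^0$ are
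\begin{equation}\label{eq:recur}
\beta_i(k)+O\Big(n^{-1/20}\big(1+\max_{k'\le k}\beta_i(k')\big)\Big).
\end{equation}
Cut the window into pieces of length $k$ and one shorter piece. By lemma \ref{lem:forget}(2), the sum over a piece is within $Cum$, in $L^2$, of the corresponding sum for a fresh walk independent of the past. For $i=3$ this is enough. For $i=1,2$ the fresh sums have mean zero by symmetry. So the conditional means of the pieces add up to at most $C(n/k)um\le n^{0.42}$ in $L^2$. After these means are subtracted the pieces are orthogonal, and (\ref{eq:recur}) follows.

Apply (\ref{eq:recur}) to the fresh walk itself, and iterate. The errors are summable. This shows first that the $\beta_i$ are bounded uniformly in $\alpha$. It then shows that, for large $K$, each $\beta_i(n)$ with $n\ge K$ is within $CK^{-c}$ of $\beta_i(k)$ for some $k\in[K,K^2]$. If the proposition holds at all scales, then from large enough $n$ we can descend to any prescribed large $k$, so the $\beta_i$ converge. This is the case for $\alpha=1$, and we now examine the limits for that value.

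The limit of $\beta_1$ is positive by Lawler's invariance principle. For $\beta_2$, let $y=Y_{s+1}$. Passing from time $s$ to $s+1$ subtracts from each of $f^0_s$ and $f^0_sH_s$ its value at $y$ times $\PP_z(\tau_y<\tau_{A_s})$. Average over the neighbors $z$ of $y$ and divide. Since $\alpha=1$, we get
\[
\EE[H_{s+1}(Y_{s+2})\mid\cF_{s+1}]=H_s(Y_{s+1}).
\]
So the sum of the $\xi_s$ telescopes to $H_{k-1}(Y_k)$. This is $Y_k+O(m)$ in a good state, and hence $\beta_2\to0$.

For $\beta_3$, with probability at least $\frac34$ the points $Y_0,\dots,Y_k$ are among the first $Ck$ points of the underlying walk $S$. Also $\EE\sum_{i'}(1+|S_{i'}-S_i|)^{-d/2}\le C$ for each $i$. By Markov's inequality, if $C_1$ is large then with probability at least $\frac12$ three quarters of the $\omega_s$ are below $C_1/2$. So $\lim\beta_3\ge\frac18$.

Choose $K$ large, and then $\alpha$ so close to $1$ that the $\beta_i$ on $[K,K^2]$ are close to their values for $\alpha=1$. Then for our window the first quantity is between $c$ and $C$, the second is as small as we like, and the third is at least $\frac1{10}$. This gives the bounds on $v$ and, by lemma \ref{lem:kernel}, the last claim.

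Finally, in (\ref{eq:D}) write $\sum a_s\cdot\xi_s=a\cdot\sum\xi_s+\sum(a_s-a)\cdot\xi_s$. The second sum has $L^2$ norm at most $\kappa\|\sum\xi_s\|_2\le C\kappa\sqrt n$, by orthogonality. In the first, $\sum\xi_s$ differs from $W$ by an arbitrarily small multiple of $\sqrt n$ in $L^2$. Since $\EE^0[W(a\cdot W)]=va+o(v\|a\|)$, (\ref{eq:drift}) follows.
\end{proof}

\section{The escape}\label{sec:escape}

We prove lemma \ref{lem:escape}. Here $R$ is large. Take $y=0$ and $\nu=z/\|z\|$. The open Euclidean ball $\fB$ with center $z$ and radius $\|z\|$ misses $A$. The walk will first move into $\fB$ through a cone, and then find its way between the parts of $A$.

Use the scale function $r=\frac12\min\{\dist(\cdot,A),\ell\}$, with the graph distance. Let $\tau$ be the first time goodness fails at a vertex of scale at least $r_0$. We abandon the walk as soon as one of the stages below fails. It then spends $O(r^2)$ steps at each scale $r$ of the first part, and at most $R^3$ steps at scales of order $\ell$. So proposition \ref{prop:trap} applies. It shows that $\tau$ occurs while the walk is at scale $r$ with probability at most $\exp(-r^c)$.

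\subsection{Through the cone}

Choose $\beta>0$ so small that the positive harmonic function vanishing on the boundary of the cone $\{x\cdot\nu>\beta\|x\|\}$ has degree less than $2$. A point $x$ of this cone with $\|x\|\le\beta\ell$ lies at depth at least $\beta\|x\|/2$ inside $\fB$.

For every large $\Lambda$ there are a compact subset $\mathcal K$ of the cone and a time limit with the following property. Brownian motion started within $\frac15$ of $\nu$ comes within $\Lambda/20$ of $\Lambda\nu$ in that time, without leaving $\mathcal K$, with probability at least $c\Lambda^{-2}$. Here $c$ does not depend on $\Lambda$.

Let $\rho_1$ be a large constant, so that the scale on $\rho_1\mathcal K$ is much larger than $r_1$. Put $\rho_k=\Lambda^{k-1}\rho_1$, and let $\fB_k$ be the ball of radius $\rho_k/10$ around $\rho_k\nu$. Stage $k$ starts in $\fB_k$. It succeeds if the walk enters $\fB_{k+1}$ within $C_\Lambda\rho_k^2$ steps, while staying in $\rho_k\mathcal K'$, where $\mathcal K'$ is a compact neighborhood of $\mathcal K$ in the cone. We end in $\fB_K$, with $\rho_K$ a small constant multiple of $\ell$, so that all stages stay well within distance $\beta\ell$ of $0$. Let $F_k$ be the maximum of $f_t$ on $\fB_k$ on arrival there.

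To reach $\fB_1$ we force the walk along a geodesic inside $\fB$, of bounded length $j$. For $\alpha=1$ the probability of this is at least $(2d)^{-j}f_{j-1}(X_j)\ge cF_1$, because $f_{t+1}$ has average at most $f_t(X_{t+1})$ over the neighbors of $X_{t+1}$. A step of probability $q$ for $\alpha=1$ has probability at least $q^\alpha/2d$ in general. So the cost is at least $cF_1^\alpha$. We condition on this event and add the geodesic to the initial past.

At the start of stage $k$, let $h$ be the harmonic extension of $f_t$ into a slightly larger region $\Omega$ than $\rho_k\mathcal K'$. By lemma \ref{lem:harnack} along a chain of balls, $0\le h-f_s\le C_\Lambda hU_{\gamma_s\cap\Omega}$ in the interior throughout the stage. So by (G3), $\nabla\log h(X_s)$ is a field until $\tau$.

Rescale space by $\rho_k$ and time by $\rho_k^2$, and apply lemmas \ref{lem:block} and \ref{lem:drift} to smooth test functions. As $\rho_k\to\infty$ the stopped walks are tight. Every limit is, after a time change of bounded speed, Brownian motion with drift $\nabla\log h+O(\varepsilon\|\nabla\log h\|)$. By Girsanov's theorem its law is within $C_\Lambda\varepsilon$ of that of the $h$-process.

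For the $h$-process the stage succeeds with probability at least $c\Lambda^{-2}h(\rho_{k+1}\nu)/h(\rho_k\nu)$, which is at least $c_\Lambda$. We fix $\varepsilon$ so small that the error is less than half of this. Further, $F_k$ and $F_{k+1}$ are comparable to $h(\rho_k\nu)$ and $h(\rho_{k+1}\nu)$, with constants independent of $\Lambda$. So if $\Lambda$ is large, then conditionally on the start of the stage
\[
\EE[F_k/F_{k+1};\ \text{success before }\tau]\ge\Lambda^{-3}-C_\Lambda\PP(\tau\text{ occurs in the stage}).
\]
Multiply these inequalities. The weights $F_1/F_k$ are at most $\rho_k^C$, so the errors total at most $\sum_k\rho_k^C\exp(-\rho_k^c)$ relative to the main term. For large $\rho_1$ we get
\[
\EE[F_1/F_K;\ \text{all stages succeed before }\tau]\ge c\ell^{-3}.
\]
The new path lies inside $\cD$, so $f_t(z)\ge R^{-5}$ throughout. By lemma \ref{lem:harnack}, $F_K\ge cR^{-5}$. A Harnack chain in $\fB$ also gives $F_1\ge R^{-C}$. If $C|\alpha-1|\le1$, the walk therefore reaches $\fB_K$ with probability at least
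\begin{equation}\label{eq:first}
cF_1^{\alpha-1}\ell^{-3}R^{-5}\ge R^{-10}.
\end{equation}

\subsection{Between the obstacles}

The ball $\fB_K$ lies at some depth $c_1\ell$ inside $\fB$. Let $g_0$ be the probability that $S$ avoids the $c_1\ell/4$-neighborhood of $A$. It is subharmonic on $\Z^d$, and by Harnack's inequality it is at least $cR^{-5}$ near $\fB_K$. Let $g(x)=\sum_yg_0(y)\phi(x-y)$, where $\phi$ is the Gaussian density of width $R^{0.998}$. Let $f$ be the probability that $S$ avoids $A$, smoothly interpolated away from $A$.

Wherever $g\ge R^{-10}/2$, the terms of $g$ with $\|x-y\|>R^{0.998}\log R$ are negligible. There we have
\[
\dist(x,A)\ge c\ell,\quad g\le Cf,\quad\|\nabla^kg\|\le R^{-0.997k}g\ \ (k\le3),\quad\Delta g\ge-R^{-3}g.
\]
The last bound follows by comparing the discrete and continuous Laplacians of $\phi$. In this region $a=\nabla\log f(X_s)$ is a field. Indeed, a point $y$ of the new path lowers $f$ by at most $f(y)G(\cdot,y)$. Points within $r/4$ of the tip have $f(y)\le Cf(X_s)$, and the rest contribute at most $CR^3\ell^{2-d}$ in all.

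Put $q=2p-2$ and $V(x)=\sum_{y\in A}\|x-y\|^{-q}$. Then
\[
\Delta V=-0.01\,dq\sum_{y\in A}\|x-y\|^{-q-2}.
\]
By the assumption on $A$, we have $V\le CR^d$, and the points farther than $R^{1.02}$ from $x$ contribute $o(1/R)$ to $V$. So $\Delta V\le-cR^{-2.04}V$ wherever $V\ge1/2R$.

Run the walk until $V\le1/R$, or $g<R^{-10}$, or $R^3/2$ steps have passed, or $\tau$ occurs. If $V\le1/R$ at the start there is nothing to do. Otherwise, counting time $t$ from the start of this part, use
\[
\varphi=\psi f^{-2}\exp(-R^{-2.5}t),\qquad\psi=g^7V^{-1/d}.
\]
Let $P=\nabla\log\psi$, and drop the errors $O(R^{-2.9})$ in $\Delta g/g$ and $\Delta f/f$. A direct computation gives
\[
\frac{\Delta\varphi+2a\cdot\nabla\varphi}{\varphi}=\Delta\log\psi+\|P\|^2-2a\cdot P+2\|a\|^2.
\]
The error $\varepsilon\|a\|$ in (\ref{eq:drift}) changes this by at most $2\varepsilon\|a\|(\|P\|+2\|a\|)$. For small $\varepsilon$ the result is still at least $\Delta\log\psi+\frac13\|P\|^2$. Now
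\begin{align*}
\Delta\log\psi&\ge-7\|\nabla\log g\|^2+d^{-1}\|\nabla\log V\|^2+cR^{-2.04},\\
\|P\|^2&\ge\tfrac{49}2\|\nabla\log g\|^2-d^{-2}\|\nabla\log V\|^2.
\end{align*}
So we gain at least $cvR^{-2.04}\varphi$ in each block. The time derivative and all other errors in $\cL\varphi$ are $O(R^{-2.3}\varphi)$. Thus $\cL\varphi\ge0$.

At the start $\varphi\ge R^{-37}$. Throughout, $\varphi\le Cg^5V^{-1/d}\le R$. If we stop because $g<R^{-10}$ or because time has run out, then $\varphi\le R^{-49}$. By (\ref{eq:stop}), with probability at least $R^{-39}$ we stop because $V\le1/R$ or at $\tau$. The latter has negligible probability, even compared with (\ref{eq:first}).

Finally wait, by (G2), until the tip is thin. The new path has at most $R^3\le Q^\theta$ points, so the tip is thin with respect to all of it. In the sum defining safety, the new path contributes at most $\frac1{10}$, and $A$ contributes at most $CV\le C/R$. The state is safe. With (\ref{eq:first}) this proves lemma \ref{lem:escape}.\qed

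\section{Closing the induction}\label{sec:ind}

Suppose that proposition \ref{prop:trap} holds up to scale $r-1$ and that (H$_j$) holds for $j\le\sqrt{r-1}$. Section \ref{sec:traps} then gives the proposition up to scale $r$, since it uses only $j\le Q^{1/10}$ and escapes at scales below $Q$. It remains to prove (H$_j$) for $j_*\le j\le\sqrt r$.

The function $z\mapsto\PP_z(S\text{ hits }y\text{ and avoids }Y[0,j])$ is at most $G(z,y)$. It vanishes on the path and is harmonic off the path and $y$. If $|y|\ge10j$, compare it with the probability of avoiding the path, using the maximum principle in $B(0,2j)$. This gives $I_j(y)\le C|y|^{2-d}$, which suffices.

For $|y|<10j$ work at the constant scale $j^2$, so that $Q=j^{0.002}$. Goodness fails by time $j+1$ with probability smaller than any power of $j$. When it holds, (G1) bounds the conditional probability in $I_j(y)$ by $CQ^d(Q^2+\|Y_{j+1}-y\|^2)^{-p'}$, where $p'=d/2-2$. Let
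\[
\Theta=Q^2+(j+1-t)/w+\|z-y\|^2,\qquad\varphi(t,z)=\Theta^{-p'}.
\]
Then $\Delta\varphi\le-4p'\varphi/\Theta$ and $n\partial_t\varphi\le p'\varphi/\Theta$. Since $Q^2/2\le\Theta\le Cj^2$, the drift and the errors in lemma \ref{lem:block} are $o(\varphi/\Theta)$. So $\cL\varphi\le0$, and (\ref{eq:stop}) gives
\[
I_j(y)\le CQ^dw^{d/2}(j+\|y\|^2)^{-p'}\le(j+\|y\|^2)^{-p}
\]
for large $j_*$. The induction is complete. All the lemmas above now hold at all scales.

\begin{proof}[Proof of theorem \ref{thm:clt}]
For times up to a multiple of $k$ use the constant scale $k^2$. Then the walk stays good with probability tending to $1$, the blocks have length $n=o(\sqrt k)$, and $\|D\|\le w/k^2$. By (\ref{eq:recur}), in all blocks with $\pi<n^{-5}$ the ratio $v/n$ tends to $\lim\beta_1^2/d>0$, and in the other blocks we may choose it so. Apply lemma \ref{lem:block} to $\varphi(x/\sqrt k)$, with $\varphi$ smooth and compactly supported. It shows that the rescaled walks are tight and that every limit solves the martingale problem for a fixed positive multiple of $\Delta$; see \cite[\S11.2]{SV}.
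\end{proof}

\section{The torus}\label{sec:torus}

We prove theorem \ref{thm:torus}. Take $e=0$, write $\varrho=|x|$, and use the scale function $r=\varrho/4d$. Let $\cG$ and $\mathfrak g$ be the discrete and continuous Green functions of the torus, described in the appendix. Put $g=\mathfrak g+CN^{2-d}$, with $C$ so large that $g$ is comparable to $\varrho^{2-d}$.

Fix $\lambda$ and a large $\rho_*$. Let $T_i=2^iN^{d/2}/\lambda$, and let $T_I$ be the last of these not exceeding $\lambda N^{d/2}$. Let $Z_t$ be the set of $X_s$, $s\le t$, for which the sum of $(1+|y-X_s|)^{-d/2}$ over $y\in\gamma_s\cap B(X_s,Q/2)$ is at most $C_1$. Let $\tau$ be the first time $t$ at which one of the following happens.
\begin{enumerate}
\item $|X_t|\le\rho_*$.
\item $t=T_I$.
\item $t\le T_0$ and $T_0g(X_t)\ge\eta_0$, a small constant.
\item $\gamma_t$ is not good at some vertex of scale at least $r_0$.
\item $|\gamma_t\cap B(0,\rho)|>\rho^{0.6d}$ for some dyadic $\rho\ge\rho_*$.
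\item $t=T_i$ for some $i$, and $|Z_t|<t/50$.
\end{enumerate}
We shall show that, with high probability, $\tau$ occurs by (1) and after $T_0$.

Reason (4) can arise only at vertices with $\varrho\ge\rho_*/2$. By proposition \ref{prop:trap}, which applies because of (5), its probability tends to $0$ as $\rho_*\to\infty$. By lemma \ref{lem:drift}, each block with $\pi<n^{-5}$ adds at least $n/20$ points to $Z$ in conditional mean. The other blocks have expected total length $O(N)$, since the $\pi$'s have bounded expected sum. By Chebyshev's inequality for martingales, (6) has probability tending to $0$ with $N$.

\subsection{The field}

Let $t<\tau$. After multiplying $f_t$ by a constant,
\[
f_t=c_t+\cG-\sum_{y\in\gamma_t}q_y\,\cG(\cdot-y),\qquad q_y\ge0,\quad\sum q_y=1.
\]
Here $c_t\geq0$ is the mean of $f_t$, and $q_y$ is its average over the neighbors of $y$. Since $\cG\ge-CN^{2-d}$,
\begin{equation}\label{eq:fup}
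f_t(x)\le c_t+C(1+\varrho)^{2-d},\qquad q_y\le Cc_t+C|y|^{2-d}.
\end{equation}
By (1) and (5), $\sum_{y\in\gamma_t}|y|^{2-d}$ is as small as we like if $\rho_*$ is large. Summing (\ref{eq:fup}) over $y$ therefore gives $c_t\ge c/(t+1)$.

For the opposite bound, a ball $B(y,\rho)$ with $y\in\gamma_t$ and $\rho\le Q/5$ contains at most $C_1(1+2\rho)^{d/2}$ points of $Z_t$, as one sees from the last of them. With (G3) and (5), this gives $\sum_{z\in Z_t}|\cG(z-y)|\le C$. Summing the equation $f_t(z)=0$ over $z\in Z_t$ gives $c_t|Z_t|\le C$. Hence
\begin{equation}\label{eq:ct}
c/T_i\le c_t\le C/T_i\qquad\text{for }T_i\le t\le T_{i+1}.
\end{equation}

Split $q_y=q_y'+q_y''$ according to the two terms in (\ref{eq:fup}), and put
\[
h=c_t+\mathfrak g-\sum_{|y|\le|X_t|/2}q''_y\,\mathfrak g(\cdot-y).
\]
Near the tip, $h$ is comparable to $c_t+g$. All charges not included in $h$ are at most $Ch(X_t)$. By (5), those farther than $r/4$ from the tip have a negligible effect. So $a=\nabla\log h(X_t)$ is a field. The charges included in $h$ have small total, so
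\begin{equation}\label{eq:a}
\begin{gathered}
\|a\|\le\frac{Cg}{\varrho(c_t+g)},\\
\|a-\nabla\log g\|\le\varepsilon/\varrho\quad\text{ if $g/c_t$ and $\rho_*$ are large.}
\end{gathered}
\end{equation}

Given $T=T_i$, put $\eta=Tg$ and $\beta=1/10d$. Then $\Delta\eta=2dTN^{-d}$ and $\|\nabla^k\eta\|\le C\eta\varrho^{-k}$. Also $\|\nabla\eta\|\ge c\eta/\varrho$ for $\varrho\le c_2N$, with $c_2$ small. Up to time $2T$, (\ref{eq:a}) and (\ref{eq:drift}) with $a=0$ give
\[
\|D\|\le Cv\eta/\varrho+r^{-1.4}.
\]
Where $\eta$ is bounded, our test functions have $M_k\le C\eta\varrho^{-k}$. The error terms in $\cL$ are then $O(\eta\varrho^{-2.4})$. This is negligible compared with $\eta^{1+\beta}\varrho^{-2}$, because $\eta^\beta\ge c\varrho^{-1/10}$.

\subsection{The lower bound}

Take $T=T_0$ and $\varphi=\eta-\eta^{1+\beta}$, up to time $\min\{T_0,\tau\}$. For $\varrho\le c_2N$, concavity contributes at most $-cv\eta^{1+\beta}\varrho^{-2}$ to $\cL\varphi$. This beats the drift term $Cv\eta^2\varrho^{-2}$ if $\eta_0$ is small. For $\varrho>c_2N$ all terms are $O(vTN^{-d})$. So
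\[
\cL\varphi\le CnTN^{-d}-cn\eta^{1+\beta}\varrho^{-2}.
\]
Since $\varphi(b)\le CTN^{2-d}\to0$, (\ref{eq:stop}) shows that (3) has probability at most
\[
CT^2N^{-d}+o(1)=C\lambda^{-2}+o(1).
\]
It also shows that the expected time spent at distance of order $\rho$ from $e$ is at most $C\rho^2(T\rho^{2-d})^{-1-\beta}\le C_\lambda\rho^{d/2+1}$.

\subsection{The upper bound}

Now take $T=T_i$, $i<I$, and work between the times $T$ and $2T$. By (\ref{eq:ct}) there is a constant $\eta_1$ such that the second part of (\ref{eq:a}) applies when $\eta\ge\eta_1/2$. Let $\psi=k(\eta)$, where $k$ is positive, decreasing and smooth on $(0,\infty)$, and
\begin{gather*}
-k'(\eta)=(1+\eta^\beta)e^{C_2\eta}\quad\text{for }\eta\le\eta_1,\\
-\eta k''/k'\le\tfrac32\quad\text{for }\eta\ge\eta_1,
\end{gather*}
with $k$ a multiple of $\eta^{-1/2}$ for large $\eta$. We have
\[
\tfrac12\Delta\psi=k'\,dTN^{-d}+\tfrac12k''\|\nabla\eta\|^2.
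\]
If $\eta\le\eta_1$ and $\varrho\le c_2N$, the drift term is at most $Cv|k'|\|\nabla\eta\|^2$, and a large $C_2$ absorbs it. If $\varrho>c_2N$ it is $o(vTN^{-d})$. If $\eta\ge\eta_1$, then by (\ref{eq:drift}) and (\ref{eq:a}) it is at most $0.9\,vk'\|\nabla\eta\|^2/\eta$, which beats the convexity of $k$. Therefore
\[
\cL\psi\le\begin{cases}-cn(TN^{-d}+\eta^{1+\beta}\varrho^{-2})&\eta\le\eta_1\\ -cn\psi\varrho^{-2}&\eta\ge\eta_1.\end{cases}
\]
In the second case $\psi\varrho^{-2}\ge cT^{-1/2}\ge TN^{-d}$ for large $N$. Since $\psi$ is bounded, (\ref{eq:stop}) shows that the walk survives the window with probability at most $CN^d/T^2$. For the last window this bounds the probability of (2) by $C\lambda^{-2}$.

The same inequality bounds the expected time spent at distance of order $\rho$ during a window. Where $\eta\le\eta_1$, the bound is $C_\lambda\rho^{d/2+1}$ as before. Where $\eta\ge\eta_1$, start (\ref{eq:stop}) at the first visit to that distance; the bound is then $C\rho^2$. Sum over the finitely many windows and over dyadic $\rho$. By Markov's inequality, (5) has probability at most $C_\lambda\rho_*^{1-0.1d}$.

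Altogether, $\tau$ occurs by reason (1), at a time between $T_0$ and $T_I$, except with probability $C\lambda^{-2}$ plus terms that vanish as $N\to\infty$ and then $\rho_*\to\infty$. These terms vanish uniformly in $\alpha$. This proves the first two claims of theorem \ref{thm:torus}.

\subsection{The last steps}

Consider the state at such a time $\tau$. The bounds (\ref{eq:fup}) and (\ref{eq:ct}) still hold. In our normalization $f_\tau(0)\ge1$. The path has not come closer to $e$ than $\rho_*$, so some neighbor of the tip has $f_\tau\ge(2d)^{-\rho_*}$.

Continue first with $\alpha=1$. The rest of the path is then the loop-erasure of a simple random walk conditioned to hit $e$ before returning to $\gamma_\tau$. By (\ref{eq:fup}), this walk leaves $B(0,\rho)$ with probability at most $C(2d)^{\rho_*+1}(c_\tau+\rho^{2-d})$. If it does not, the path ends within $|B(0,\rho)|$ steps. By (\ref{eq:close}), for general $\alpha$ the path ends within that many steps except with probability
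\[
C(2d)^{\rho_*+1}(c_\tau+\rho^{2-d})+C|B(0,\rho)|\,|\alpha-1|.
\]
Let $N\to\infty$, then $\alpha\to1$, then $\rho\to\infty$, then $\rho_*\to\infty$. After adjusting $\lambda$ by a factor $2$, this proves the last claim of theorem \ref{thm:torus}.\qed

\appendix
\section{Standard facts}

\subsection*{Bounds uniform in the dimension}
Let $k=300\theta$ and $d\ge2k$. With absolute constants, for $i,\rho\ge1$,
\begin{equation}\label{eq:unif}
\PP(S_i\in B(z,\rho))\le C(\rho^2/i)^k,\qquad p_i(y)\le Cd^{-0.99}i^{-3\theta}.
\end{equation}
To see this, map the $j$th unit vector of $\Z^d$ to the unit vector of $\Z^{2k}$ numbered $j$ modulo $2k$. The image of $S$ is a symmetric walk which takes each step with probability at least $1/8k$. So its transition probabilities are at most $Ci^{-k}$. This gives the first bound. Interpolating with $p_i\le1/2d$ gives the second. Since $p_i(y)=0$ for $i<|y|$, we also get $G(0,y)\le C|y|^{-2\theta}$. Summing $\min\{1,C|A|i^{-k}\}$ over $i$ gives
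\begin{equation}\label{eq:unif2}
U_A\le C|A|^{1/100}.
\end{equation}

\subsection*{Potential theory}
We use the following from \cite[chapter 1]{L96} and \cite[chapters 2, 4, 6]{LL}. We have $\sum_{i>j}p_i(y)\le C(1+j+\|y\|^2)^{1-d/2}$ and $G(0,y)=c_d\|y\|^{2-d}+O(\|y\|^{-d})$. Hence
\begin{equation}\label{eq:vol}
U_A\le C|A|^{2/d}.
\end{equation}
A positive harmonic function $h$ on a ball of radius $r$ satisfies Harnack's inequality on any proportionally smaller ball. There its differences of order $k$ are at most $C_kr^{-k}h$. Local polynomial interpolation with a partition of unity therefore extends it to a smooth function, with the same bounds on derivatives and with $|\Delta h|\le Cr^{-3}h$. We use this extension whenever we differentiate such a function.

On the torus, $\cG$ is the function of mean zero with $(I-P)\cG=\delta_0-N^{-d}$, where $P$ is the transition operator of $S$. Its continuous analog $\mathfrak g$ has mean zero and satisfies $-\Delta\mathfrak g/2d=\delta_0-N^{-d}$. The function $\mathfrak g-c_d\|x\|^{2-d}$ is smooth on a fundamental cube, with derivatives of order $k$ bounded by $CN^{2-d-k}$. Also $\cG=\mathfrak g+O(|x|^{-d})$ off the origin. This follows by integrating the local central limit theorem up to time $N^2$, and the Fourier series of the heat kernel afterwards.

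\subsection*{Loop-erased walk}
For $\alpha=1$, the continuation of the path from any past is the loop-erasure of $S$, started at the tip and conditioned not to return to the past (on the torus, not before hitting $e$) \cite{L87}. In dimension $d\ge5$, the time at which $S$ last visits the $k$th point of its loop-erasure is almost surely asymptotic to a constant multiple of $k$. The rescaled loop-erasure converges to a non-degenerate Brownian motion. See \cite{L80} and \cite[\S7.7]{L96}.

\begin{thebibliography}{LEP86}
\bibitem[BK05]{BK} I. Benjamini and G. Kozma, \emph{Loop-erased random walk on a torus in dimensions 4 and above}, Comm. Math. Phys. 259 (2005), 257--286.
\bibitem[C26]{C} G. Cai, \emph{A quadratic ancestor inequality for spanning trees}, arXiv:2610.22180.
\bibitem[EK26]{EK} D. Elboim and G. Kozma, \emph{Once-reinforced random walk in high dimensions}, arXiv:2601.17972.
\bibitem[ES22]{ES} D. Elboim and A. Sly, \emph{Infinite cycles in the interchange process in five dimensions}, arXiv:2211.17023.
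\bibitem[KY11]{KY} G. Kozma and A. Yadin, \emph{I knew I should have taken that left turn at Albuquerque}, ALEA 8 (2011), 225--234.
\bibitem[L80]{L80} G. F. Lawler, \emph{A self-avoiding random walk}, Duke Math. J. 47 (1980), 655--693.
\bibitem[L87]{L87} G. F. Lawler, \emph{Loop-erased self-avoiding random walk and the Laplacian random walk}, J. Phys. A 20 (1987), 4565--4568.
\bibitem[L96]{L96} G. F. Lawler, \emph{Intersections of random walks}, Birkh\"auser, 1996.
\bibitem[L06]{L06} G. F. Lawler, \emph{The Laplacian-$b$ random walk and the Schramm-Loewner evolution}, Illinois J. Math. 50 (2006), 701--746.
\bibitem[LL10]{LL} G. F. Lawler and V. Limic, \emph{Random walk: a modern introduction}, Cambridge University Press, 2010.
\bibitem[LEP86]{LEP} J. W. Lyklema, C. Evertsz and L. Pietronero, \emph{The Laplacian random walk}, Europhys. Lett. 2 (1986), 77--82.
\bibitem[PR04]{PR} Y. Peres and D. Revelle, \emph{Scaling limits of the uniform spanning tree and loop-erased random walk on finite graphs}, arXiv:math/0410430.
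\bibitem[R14]{R} B. R\'ath, \emph{A short proof of the phase transition for the vacant set of random interlacements}, arXiv:1407.8460.
\bibitem[S09]{S} J. Schweinsberg, \emph{The loop-erased random walk and the uniform spanning tree on the four-dimensional discrete torus}, Probab. Theory Related Fields 144 (2009), 319--370.
\bibitem[SV79]{SV} D. W. Stroock and S. R. S. Varadhan, \emph{Multidimensional diffusion processes}, Springer, 1979.
\end{thebibliography}
\end{document}
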